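\documentclass[letterpaper, 12pt]{article}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{fvector}{The $f$-Vector Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title{The $f$-Vector Conjecture for Tropical Linear Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Speyer's $f$-vector conjecture: among tropical $d$-planes in $n$-space, the series-parallel ones have the largest number of bounded faces in every dimension. No realizability hypothesis is needed, and the bound holds for non-regular matroidal subdivisions as well. We deduce it from a formula for the $g$-polynomial of an arbitrary connected matroid in which every term is nonnegative. This also proves the $g$-positivity conjecture.

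The formula gives more than was conjectured. The difference between the maximal $f$-polynomial and that of any tropical linear space is $1+t$ times a polynomial with nonnegative coefficients.
\end{abstract}

\section{Introduction and Summary}

Let $0<d<n$. A tropical $d$-plane in $n$-space is a polyhedral complex $L \subset \RR^n$ dual to a regular subdivision of the hypersimplex $\Delta(d,n)$ into matroid polytopes. Call a face of $L$ bounded if it is bounded modulo $(1,\ldots,1)$. The bounded $i$-dimensional faces of $L$ then correspond to the interior $(n-i)$-dimensional faces of the subdivision. The space $L$ is \emph{series-parallel} if every facet of the subdivision is the polytope of a series-parallel matroid.

The main theorem of \cite{Sp1} says that the tropical linear spaces built from hyperplanes by dualization and transverse intersection are series-parallel and all have one and the same $f$-vector. Speyer proposed that this $f$-vector is the largest possible.

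\begin{fvector}
For each $i$, a tropical $d$-plane in $n$-space has at most $\binom{n-2i}{d-i}\binom{n-i-1}{i-1}$ bounded faces of dimension $i$. All of these bounds are attained if and only if the space is series-parallel.
\end{fvector}

The cases $i=1$ and $d=2$, and the case $i=d$ for $n=2d$ or $2d+1$, are treated in \cite{Sp1}. Later work has centered on a matroid invariant $g_M(t)=\sum g_i(M)t^i$, introduced in \cite{Sp2} and extended to all matroids by Fink and Speyer \cite{FS}. Its formal properties give the equality statement, and they reduce the inequalities to the \emph{$g$-positivity conjecture}, that $g_i(M)\geq 0$ for all $i$ and $M$. Speyer \cite{Sp2} proved this for matroids realizable in characteristic zero, using Kawamata--Viehweg vanishing. It is also known for Schubert matroids \cite{Ferroni}, sparse paving matroids \cite{FerSch}, paving matroids \cite{Wang3} and split matroids \cite{GaoXie}.

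For a general matroid of rank $d$, the coefficient $g_1(M)$ is Crapo's beta invariant. The coefficient $\omega(M)=g_d(M)$ was shown to be nonnegative by Berget and Fink \cite{BF}, and again by Eur, Fink and Larson \cite{EFL}. Fink, Shaw and Speyer \cite{FSS} deduce $g$-positivity from this when $M/F$ is connected for every proper flat $F$. An early version of \cite{FSS} omitted that hypothesis, and the $f$-vector conjecture was announced in \cite{BF} on the strength of it. With the hypothesis restored, the intermediate coefficients were left open in every rank above three; see the account in \cite{Wang3}.

We settle both conjectures.

\begin{theorem}\label{main}
The $f$-vector conjecture is true.
\end{theorem}

\begin{theorem}\label{gpos}
If $M$ is a connected matroid on at least two elements, then
$$g_M(t)=t+t(1+t)\,r_M(t),$$
where $r_M$ has nonnegative integer coefficients. In particular, the $g$-polynomial of every matroid has nonnegative coefficients.
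\end{theorem}

The factor $1+t$ yields inequalities stronger than the conjectured ones. They hold for subdivisions of any connected matroid polytope $P_M$.

\begin{theorem}\label{faces}
Let $M$ be a connected matroid on $n\geq 2$ elements and let $\DD$ be a matroidal subdivision of $P_M$, regular or not. Let $f_i$ be the number of interior faces of $\DD$ of dimension $n-i$. Then
$$g_M(t)-\sum_i f_it^i=(1+t)\sum_{i\geq 1} b_it^i \qquad\text{with all } b_i\geq 0.$$
Moreover, the following are equivalent:
\begin{enumerate}
\item $f_i=g_i(M)$ for all $i$.
\item $f_2=g_2(M)$.
\item $f_1=g_1(M)$.
\item Every facet of $\DD$ is the polytope of a series-parallel matroid.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus each alternating sum $f_i-f_{i-1}+\cdots\pm f_1$ is also maximized by the series-parallel spaces. By \cite[Section 2]{Sp1}, theorem \ref{main} further implies that a tropical $d$-plane in $n$-space has at most $\binom{n-i-1}{d-i}\binom{2n-d-1}{i-1}$ faces of dimension $i$, bounded or not.
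\end{remark}

The paper is organized as follows. In section \ref{basic} we fix notation, list the known properties of $g_M$, and derive theorems \ref{main} and \ref{faces} from theorem \ref{gpos}.

In section \ref{integral} we write $g_M$ as an integral with respect to Euler characteristic. The integral runs over the normal cones at the vertices of $P_M$, translated by a generic vector. The tools here are the two main theorems of \cite{FS} and the $K$-theoretic product rule of Wang \cite{Wang1}. This is the only section that uses algebraic geometry.

In section \ref{lex} we study an alternating sum over chains of sets lying on one side of a hyperplane. When the hyperplane is lexicographic, the sum obeys a deletion--contraction recursion and is a $q$-analogue of the beta invariant.

In section \ref{formula} we evaluate the integral by sweeping a hyperplane across each normal cone. Connectedness of $M$ lets us choose the hyperplane to be lexicographic, and every local contribution is then a product of the sums of section \ref{lex}. The result is a positive formula for $g_M$, theorem \ref{peaks}, from which theorem \ref{gpos} follows. We do not use the nonnegativity of $\omega$, so we obtain a new proof of that as well.

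\section{Basic Definitions and Results}\label{basic}

Throughout, $E$ is a set of $n$ elements, $e_X=\sum_{i\in X}e_i$ for $X\subseteq E$, and $V=\RR^E/\RR e_E$. Our reference for matroids is \cite{Oxley}.

An ordered partition $\sigma=(E_1,\ldots,E_k)$ of $E$ into nonempty blocks defines a relatively open cone in $V$, also called $\sigma$. It consists of the $x$ that are constant on each block and strictly decrease from each block to the next. These \emph{braid cones} partition $V$. The cone $\sigma$ has dimension $k-1$, and its rays are spanned by the $e_{F_a}$ for $1\leq a<k$, where $F_a=E_1\cup\cdots\cup E_a$ and $F_0=\emptyset$.

For a matroid $M$ on $E$ and $x\in V$, let $M_x$ be the matroid whose bases are the bases of $M$ of largest $x$-weight. It depends only on the braid cone $\sigma$ containing $x$, and is given by
$$M_x=M_\sigma=\bigoplus_{a=1}^k (M|F_a)/F_{a-1}.$$

For a partition $\pi$ of $E$, let $V_\pi\subseteq V$ consist of the vectors constant on each block. We call these \emph{partition subspaces}; they are closed under intersection. As in \cite[Section 3]{Sp1}, two partitions $\pi$ and $\pi'$ determine a bipartite multigraph $\Gamma(\pi,\pi')$. Its vertices are the blocks of $\pi$ and the blocks of $\pi'$. Its edge set is $E$, with $i$ joining the two blocks that contain it.

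We call $w\in V$ \emph{generic} if it lies in none of the finitely many proper subspaces of the form $V_\pi+V_{\pi'}$.

\begin{lemma}\label{forest}
Let $w$ be generic, and suppose that $x\in V_\pi$ and $x+w\in V_{\pi'}$. Then $V_\pi+V_{\pi'}=V$ and $\Gamma(\pi,\pi')$ is a forest. If also $V_\pi\cap V_{\pi'}=0$, it is a tree.
\end{lemma}

\begin{proof}
We have $w\in V_\pi+V_{\pi'}$, so this sum is $V$. If the graph has $c$ components, then $\dim (V_\pi\cap V_{\pi'})=c-1$. Hence $n-1=(|\pi|-1)+(|\pi'|-1)-(c-1)$. So the number of edges is the number of vertices minus $c$, which characterizes forests.
\end{proof}

On the span of the indicator functions of closed convex polyhedra in $V$, there is a unique linear functional $\int$ that gives every nonempty such polyhedron the value $1$; see \cite{Barvinok}. Let $R$ be a nonempty polyhedron containing no line, with relative interior $R^\circ$. Euler's relation gives
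\begin{equation}\label{euler}
\int 1_{R^\circ}=\begin{cases}(-1)^{\dim R}&\text{if $R$ is bounded,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}

We write $T_M$ for the Tutte polynomial and $\beta(M)$ for the beta invariant. If $M$ has at least two elements, then $\beta(M)>0$ exactly when $M$ is connected \cite{Crapo}, and $\beta(M)=1$ exactly when $M$ is series-parallel \cite{Bryl}.

The definition of $g_M$ is recalled in theorem \ref{finkspeyer}. By convention $g_M=0$ if $M$ has a loop or a co-loop. The following properties are established in \cite{Sp2} and \cite{FS}; see also \cite[Section 9]{FerSch}.

\begin{prop}\label{known}
For matroids without loops or co-loops:
\begin{enumerate}
\item $g_{M\oplus M'}=g_M\,g_{M'}$.
\item If $\DD$ is a matroidal subdivision of $P_M$, then $g_M=\sum g_N$, summed over the interior faces $P_N$ of $\DD$.
\item $g_1(M)=\beta(M)$, and $g_M(t)=t$ if $M$ is series-parallel.
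\item The uniform matroid of rank $d$ on $n$ elements has $g_i=\binom{n-2i}{d-i}\binom{n-i-1}{i-1}$.
\end{enumerate}
\end{prop}

We first explain how the face counts follow from theorem \ref{gpos}. The argument is the one in \cite{Sp2}, with the factor $1+t$ carried along.

\begin{proof}[Proof of theorems \ref{main} and \ref{faces}, assuming theorem \ref{gpos}]
Let $P_N$ be an interior face of $\DD$ of dimension $n-i$. Then $N$ has no loops or co-loops and has $i$ connected components. By theorem \ref{gpos} and multiplicativity, $g_N(t)-t^i$ is $t(1+t)$ times a polynomial with nonnegative coefficients. Summing over the interior faces gives the displayed formula of theorem \ref{faces}.

Clearly (1) implies (2). Since $g_1(M)-f_1=b_1$ and $g_2(M)-f_2=b_1+b_2$, (2) implies (3). Next, $g_1(M)-f_1$ is the sum of $\beta(N)-1$ over the facets $P_N$, so (3) implies (4). Finally, assume (4). The components of any interior face are connected minors, on at least two elements, of a series-parallel matroid, so they are series-parallel. Each interior face of dimension $n-i$ therefore has $g$-polynomial $t^i$, and (1) follows.

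Theorem \ref{main} is the case in which $M$ is uniform and $\DD$ is regular.
\end{proof}

\section{An Integral Formula}\label{integral}

Let $\mathcal X$ be the permutohedral variety, the smooth projective toric variety of the fan of braid cones. The orbit closure $\mathcal X_\sigma$ belonging to $\sigma=(E_1,\ldots,E_k)$ is the product of the permutohedral varieties of the blocks. For $\xi\in K(\mathcal X)$ and $x\in\sigma$, put
$$\xi(x)=\chi(\mathcal X_\sigma,\ \xi|_{\mathcal X_\sigma}).$$

For a polytope $P\subset\RR^E$, let $P^x$ be the face on which $x$ is maximized. A lattice polytope $P$ is a \emph{generalized permutohedron} if $P^x$ depends only on the braid cone containing $x$. It then defines a nef line bundle $\LL_P$ on $\mathcal X$, and $\LL_{P+P'}=\LL_P\otimes\LL_{P'}$. By the standard dictionary \cite{CLS},
\begin{equation}\label{toric}
\LL_P(x)=\#(P^x\cap\ZZ^E),\qquad \LL_P^{-1}(x)=(-1)^{\dim P^x}\,\#\big((P^x)^\circ\cap\ZZ^E\big).
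\end{equation}

The classes $\LL_P$ span $K(\mathcal X)$. Indeed, line bundles span the $K$-ring of a smooth projective toric variety, and each line bundle has the form $\LL_P\otimes\LL_{P'}^{-1}$. Since $1-\LL_{P'}$ is nilpotent, $\LL_{P'}^{-1}$ is a polynomial in $\LL_{P'}$.

The next result is a case of Wang's product rule \cite{Wang1}, which is the $K$-theoretic counterpart of the fan displacement rule of Fulton and Sturmfels \cite{FulSturm}. We include a short proof.

\begin{prop}\label{product}
If $w$ is generic, then $\chi(\mathcal X,\xi\xi')=\int\xi(x)\,\xi'(x+w)$ for all $\xi,\xi'\in K(\mathcal X)$.
\end{prop}

\begin{proof}
By bilinearity we may take $\xi=\LL_P$ and $\xi'=\LL_{R}$. Fix a lift of $w$ to $\RR^E$. Call $(p,r)\in P\times R$ \emph{matched} if there is an $x$ with $p\in P^x$ and $r\in R^{x+w}$. For a fixed pair, these $x$ form a closed convex polyhedron. So by (\ref{toric}) the integral counts the matched pairs of lattice points. The left side counts the lattice points of $P+R$. It therefore suffices to show that each lattice point $m$ of $P+R$ is the sum of exactly one matched pair, and that this pair is integral.

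Choose $(p,r)\in P\times R$ maximizing $w\cdot r$ subject to $p+r=m$. By linear programming duality there is an $x$ such that $(p,r)$ maximizes $w\cdot r+x\cdot(p+r)$ on all of $P\times R$. So $(p,r)$ is matched by $x$. Conversely, every matched pair with sum $m$ is optimal for this program, and every optimal pair lies in $P^x\times R^{x+w}$.

Let $\pi$ and $\pi'$ be the partitions of $E$ into level sets of $x$ and of $x+w$. The sum of the coordinates in a block of $\pi$ is constant on $P^x$, and is an integer. The same holds for $\pi'$ and $R^{x+w}$. So, for an optimal pair $(p,m-p)$, the sum of the $p_i$ over the edges at each vertex of $\Gamma(\pi,\pi')$ is a prescribed integer. This graph is a forest by lemma \ref{forest}. Removing leaves one at a time shows that $p$ is uniquely determined and integral.
\end{proof}

Berget, Eur, Spink and Tseng \cite{BEST} attach to each matroid $M$ on $E$ tautological classes $\mathcal S_M$ and $\mathcal Q_M$ in $K(\mathcal X)$. Set
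$$\Lambda_M(u,v)=\sum_{i,j}\ [\textstyle\bigwedge^i\mathcal S_M]\,[\bigwedge^j\mathcal Q_M^\vee]\ u^iv^j.$$
To fix conventions, let $\sigma$ be a full-dimensional braid cone and let $B$ be the unique basis of $M_\sigma$. At the corresponding torus fixed point, the equivariant lifts of $\LL_{P_M}$ and $\Lambda_M(u,v)$ restrict to
\begin{equation}\label{local}
\prod_{i\in B}z_i\qquad\text{and}\qquad\prod_{i\in B}(1+uz_i^{-1})\prod_{i\notin B}(1+vz_i).
\end{equation}

\begin{theorem}[Fink and Speyer]\label{finkspeyer}
For every matroid $M$ on $E$,
$$\chi\big(\mathcal X,\ \LL_{P_M}\Lambda_M(u,v)\big)=T_M(u+1,v+1).$$
If $M$ has $c$ connected components and has no loops or co-loops, then
$$\chi\big(\mathcal X,\ \Lambda_M(u,v)\big)=(-1)^c\,g_M(uv-1).$$
\end{theorem}

\begin{proof}
These are the two main theorems of \cite{FS}. In the notation used there, $u=\alpha-1$, $v=\beta-1$ and $g_M(t)=(-1)^ch_M(-t)$. For the passage from the Grassmannian to $\mathcal X$, see \cite[Section 10]{BEST}.
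\end{proof}

The second formula may be taken as the definition of $g_M$. Putting $u=v=0$ in it gives
\begin{equation}\label{minusone}
g_M(-1)=(-1)^c.
\end{equation}

For a basis $B$ of $M$, let $C_B\subseteq V$ be the normal cone of $P_M$ at $e_B$. It is the closed, full-dimensional cone of those $y$ for which $B$ is a basis of $M_y$. Its interior $C_B^\circ$ consists of the $y$ for which $B$ is the only basis of $M_y$.

Write $\theta_N=T_N(-t,0)$; up to sign, this is the characteristic polynomial of $N$ evaluated at $1+t$. It is multiplicative in direct sums, equals $0$ on a loop, and equals $-t$ on a co-loop. If $e$ is neither a loop nor a co-loop, then $\theta_N=\theta_{N\setminus e}+\theta_{N/e}$.

\begin{prop}\label{gint}
If $M$ is connected, $n\geq2$ and $w$ is generic, then
$$g_M(t)=-\sum_{B}\int\theta_{M_x}\cdot 1_{C_B^\circ-w}(x),$$
where $B$ runs over the bases of $M$.
\end{prop}

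\begin{proof}
Apply proposition \ref{product} to the coefficients of $\xi=\LL_{P_M}\Lambda_M(u,v)$ and to $\xi'=\LL_{P_M}^{-1}$.

By (\ref{local}), the restriction of $\xi$ to $\mathcal X_\sigma$ is the external product of the corresponding classes of the minors $(M|F_a)/F_{a-1}$. So the first formula of theorem \ref{finkspeyer} gives $\xi(x)=T_{M_x}(u+1,v+1)$; compare \cite[Section 9]{Wang1}.

The only lattice points of $P_M$ are its vertices. So by (\ref{toric}), $\xi'(y)$ is $1$ when $M_y$ has a single basis and is $0$ otherwise. That is, $\xi'(y)=\sum_B1_{C_B^\circ}(y)$.

Finally, $\chi(\mathcal X,\xi\xi')=-g_M(uv-1)$ by the second formula of theorem \ref{finkspeyer}. Set $u=-1-t$ and $v=-1$.
\end{proof}

\begin{remark}
For realizable $M$, proposition \ref{gint} computes the Euler characteristics of the bundles of logarithmic forms on the wonderful compactification, twisted by the inverse of the log canonical bundle. The logarithmic Akizuki--Nakano vanishing theorem suggested the argument below, but is not used in it. The same bundles twisted by a nef line bundle, rather than by its inverse, are studied with the product rule in \cite{Wang2}.
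\end{remark}

\section{A Refinement of the Beta Invariant}\label{lex}

Let $E$ be nonempty and totally ordered, with first element $o$. For $\ell:E\to\RR$, write $\ell(X)=\sum_{i\in X}\ell(i)$. We call $\ell$ \emph{lexicographic} if $\ell(E)=0$ and, for every nonempty $X\subseteq E\setminus\{o\}$, the number $\ell(X)$ is nonzero and has the sign of $\ell(\min X)$. The order is regarded as part of the data of $\ell$. A lexicographic $\ell$ is a linear functional on $V$, and $\ell(X)\neq0$ for every nonempty proper subset $X$.

\begin{lemma}\label{coarsen}
Let $\ell$ be lexicographic and let $(A_i)_{i\in I}$ be a partition of $E$ into nonempty sets. Order $I$ according to the elements $\min A_i$. Then $i\mapsto\ell(A_i)$ is lexicographic on $I$.
\end{lemma}

\begin{proof}
The total sum is $\ell(E)=0$. Let $J\subset I$ be nonempty and omit the first element of $I$, and let $j=\min J$. Then $\bigcup_{i\in J}A_i$ and $A_j$ both omit $o$ and have the same least element. So $\ell$ is nonzero and has the same sign on both.
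\end{proof}

Suppose $n\geq2$ and let $e$ be the last element of $E$. Merging $e$ into $o$ gives a lexicographic function $\bar\ell$ on $E\setminus e$. We have
\begin{equation}\label{signs}
\sign\ell(X)=\sign\bar\ell(X\setminus e)\qquad\text{whenever }\emptyset\neq X\setminus e\neq E\setminus e.
\end{equation}
If $o\notin X$, this is because both signs are that of $\ell(\min X)$. If $o\in X$, pass to complements.

For a matroid $N$ on $E$ we define a polynomial $\beta_\ell(N;q)$ by recursion. If $n=1$, it is $1$ for a co-loop and $0$ for a loop. If $n\geq2$, it is $0$ when $e$ is a loop or a co-loop, and otherwise
$$\beta_\ell(N;q)=\begin{cases}\beta_{\bar\ell}(N\setminus e;q)+\beta_{\bar\ell}(N/e;q)&\text{if }\ell(e)>0,\\ \beta_{\bar\ell}(N\setminus e;q)+q\,\beta_{\bar\ell}(N/e;q)&\text{if }\ell(e)<0.\end{cases}$$
Its coefficients are nonnegative integers. At $q=1$ this is Crapo's recursion, so $\beta_\ell(N;1)=\beta(N)$.

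Call an ordered partition $\rho=(D_1,\ldots,D_m)$ of $E$ \emph{$\ell$-negative} if $\ell(D_1\cup\cdots\cup D_j)<0$ for $1\leq j<m$. Equivalently, $\ell$ is negative on every ray of the braid cone $\rho$.

\begin{prop}\label{halfspace}
For every matroid $N$ on $E$ and every lexicographic $\ell$,
$$\sum_{\rho\ \ell\text{-negative}}(-1)^{\dim\rho}\,\theta_{N_\rho}=-t\,\beta_\ell(N;1+t).$$
\end{prop}

\begin{proof}
Call the left side $\Psi_\ell(N)$. The claim is clear for $n=1$, so we let $n\geq2$ and check that $\Psi$ obeys the recursion defining $\beta_\ell$. If $e$ is a loop of $N$, then it is a loop of every $N_\rho$ and $\Psi_\ell(N)=0$. Assume from now on that $e$ is not a loop.

By (\ref{signs}), erasing $e$ from an $\ell$-negative partition of $E$ gives an $\bar\ell$-negative partition of $E\setminus e$. Fix an $\bar\ell$-negative partition $\bar\rho=(D_1,\ldots,D_m)$, and put $Y_j=D_1\cup\cdots\cup D_j$ and $Y_0=\emptyset$. By (\ref{signs}) again, the $\ell$-negative partitions lying over $\bar\rho$ are obtained in exactly the following ways:
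\begin{enumerate}
\item Add $e$ to the block $D_j$, where $1\leq j\leq m$.
\item Insert the block $\{e\}$ immediately after $D_j$, where $1\leq j\leq m-1$.
\item Insert the block $\{e\}$ at the beginning if $\ell(e)<0$, or at the end if $\ell(e)>0$.
\end{enumerate}
We add up their contributions to $\Psi_\ell(N)$, omitting the common factor $(-1)^{m-1}$. Write
$$\theta'=\theta_{(N\setminus e)_{\bar\rho}},\qquad\theta''=\theta_{(N/e)_{\bar\rho}}.$$

Let $s\geq 1$ be the least index such that $e$ lies in the closure of $Y_s$. If $e$ is a co-loop of $N$, put $s=m+1$. For $j\neq s$, the matroids $N\setminus e$ and $N/e$ induce the same minor on $D_j$, where the induced minor is obtained by restricting to $Y_j$ and contracting $Y_{j-1}$.

Suppose we add $e$ to $D_j$. If $j<s$, then $e$ is a co-loop of $N_\rho$ and the contribution is $-t\theta''$. If $j>s$, then $e$ is a loop of $N_\rho$ and the contribution is $0$. If $j=s$, then $e$ is neither, and deletion--contraction gives $\theta'+\theta''$.

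Suppose instead that we insert $\{e\}$ after the first $j$ blocks, where $0\leq j\leq m$. This raises the dimension by one. If $j<s$, then $e$ is a co-loop of $N_\rho$ and the contribution is $+t\theta''$. If $j\geq s$, then $e$ is a loop of $N_\rho$ and the contribution is $0$.

If $e$ is a co-loop of $N$, the total is $-mt\theta''+(m-1)t\theta''+t\theta''=0$. Otherwise $s\leq m$, and (1) and (2) together give
$$-(s-1)t\theta''+(\theta'+\theta'')+(s-1)t\theta''=\theta'+\theta''.$$
In this case (3) adds $t\theta''$ if $\ell(e)<0$, and nothing if $\ell(e)>0$. Summing over $\bar\rho$ gives the recursion, with $q=1+t$.
\end{proof}

\begin{remark}
The flats on one side of a generic hyperplane form the filtered geometric lattices of Adiprasito and Bj\"orner \cite{AB}. We need nothing about their topology, because we only ever use lexicographic hyperplanes.
\end{remark}

To obtain the factor $1+t$ in theorem \ref{gpos}, we will need to know when $\beta_\ell$ has a constant term.

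\begin{lemma}\label{spans}
If $n\geq2$ and $\beta_\ell(N;0)\neq0$, then $S=\{i:\ell(i)>0\}$ spans $N$.
\end{lemma}

\begin{proof}
The last element $e$ is neither a loop nor a co-loop. If $n=2$, then $N$ consists of two parallel elements, one of which lies in $S$.

Let $n\geq3$. By (\ref{signs}), the set on which $\bar\ell$ is positive is $S\setminus e$. If $\beta_{\bar\ell}(N\setminus e;0)\neq0$, then by induction $S\setminus e$ spans $N\setminus e$, and hence spans $N$. Otherwise $e\in S$ and $\beta_{\bar\ell}(N/e;0)\neq0$. Then $S\setminus e$ spans $N/e$, so $S$ spans $N$.
\end{proof}

\section{A Positive Formula for the $g$-Polynomial}\label{formula}

From now on $M$ is a connected matroid on $E$, $n\geq2$, and $w$ is generic. We will evaluate each integral in proposition \ref{gint} by grouping cells according to their highest vertex, as in Banchoff's polyhedral Morse theory \cite{Banchoff}. Rapidly decreasing weights are used to count tropical critical points in \cite{AEP}; here they serve instead as the height function.

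\begin{lemma}\label{height}
For every basis $B$ of $M$, there are an order on $E$ and a lexicographic functional $\ell_B$ that is strictly positive on $C_B\setminus\{0\}$.
\end{lemma}

\begin{proof}
Form the bipartite graph on $E$ in which $j\in B$ is joined to $i\notin B$ when $(B\setminus j)\cup i$ is a basis. The cone $C_B$ is cut out by the inequalities $y_j\geq y_i$, one for each edge. The graph is connected because $M$ is connected \cite[Section 4.3]{Oxley}.

List $E$ as $i_1,\ldots,i_n$ so that each $i_m$ with $m\geq2$ is adjacent to an earlier element, and choose one such edge for each $m$. Let $\lambda_m(y)=y_j-y_i$ be the corresponding functional, and set
$$\ell_B=\sum_{m=2}^n2^{-m}\lambda_m.$$
Each $\lambda_m$ is nonnegative on $C_B$. The chosen edges form a spanning tree, so the $\lambda_m$ vanish simultaneously only at $0\in V$. This proves the positivity.

Suppose that $X$ omits $i_1$ and has least element $i_m$. Then $\lambda_{m'}(e_X)=0$ for $m'<m$. Also $\lambda_m(e_X)$ is $1$ if $i_m\in B$ and $-1$ otherwise. The remaining terms of $\ell_B(e_X)$ total less than $2^{-m}$ in absolute value. So $\ell_B(e_X)$ is nonzero, with a sign that depends only on $\min X$.
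\end{proof}

Fix such an $\ell_B$ for each $B$. For the next few paragraphs we also fix $B$, and write $\ell=\ell_B$ and $Q=C_B-w$.

Given $x\in Q$, let $\sigma=(E_1,\ldots,E_k)$ be the braid cone containing $x$, and let $\tau$ be the smallest face of $C_B$ containing $x+w$. The linear span of $\sigma$ is the partition subspace $V_\sigma$. The span of $\tau$ is cut out by equations of the form $y_i=y_j$, so it too is a partition subspace. We denote it by $V_\tau$, and use $\tau$ for the partition as well.

Call $x$ a \emph{corner} if $V_\sigma\cap V_\tau=0$. There are finitely many corners. At a corner, lemma \ref{forest} shows that $V=V_\sigma\oplus V_\tau$ and that $\Gamma(\sigma,\tau)$ is a tree. So there is a unique decomposition
$$\ell=\ell'+\ell'',\qquad\ell'|_{V_\sigma}=0,\quad\ell''|_{V_\tau}=0.$$
For each block $E_a$, let $M_a=(M|F_a)/F_{a-1}$, and define $\ell_a:E_a\to\RR$ by $\ell_a(i)=\ell'(e_i)$.

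\begin{lemma}\label{inherit}
At a corner, each $\ell_a$ is lexicographic for a suitable order on $E_a$.
\end{lemma}

\begin{proof}
The elements $i\in E_a$ are the edges of the tree $\Gamma(\sigma,\tau)$ at the vertex $E_a$. Let $A_i\subseteq E$ be the edge set of the branch that leaves this vertex along $i$, including $i$ itself. The sets $A_i$, for $i\in E_a$, partition $E$.

At every vertex other than $E_a$, the edges lie either all inside $A_i$ or all outside it. So $A_i$ is a union of blocks of $\tau$, and $A_i\setminus i$ is a union of blocks of $\sigma$. Therefore
$$\ell_a(i)=\ell'(e_i)=\ell'(e_{A_i})=\ell(A_i).$$
Now apply lemma \ref{coarsen}.
\end{proof}

Call a corner $x$ a \emph{peak} of $B$ if $\ell''$ is strictly negative on $C_B\setminus\tau$. As the next proof shows, this means that $x$ is the unique highest point of $\sigma\cap Q$. To a peak we attach the polynomial
$$W(B,x)=t^k\prod_{a=1}^k\beta_{\ell_a}(M_a;1+t),$$
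which has nonnegative integer coefficients.

\begin{theorem}\label{peaks}
We have
$$g_M(t)=\sum_B\ \sum_{x\text{ a peak of }B}W(B,x).$$
\end{theorem}

\begin{proof}
Fix $B$. By proposition \ref{gint}, it is enough to show that $\int\theta_{M_x}1_{Q^\circ}(x)$ equals $-\sum W(B,x)$, summed over the peaks of $B$.

If a braid cone $\rho$ meets $Q^\circ$, then $\rho\cap Q^\circ$ is the relative interior of the polyhedron $R_\rho=\bar\rho\cap Q$. This polyhedron has dimension $\dim\rho$ and contains no line. By (\ref{euler}),
\begin{equation}\label{cells}
\int\theta_{M_x}1_{Q^\circ}(x)=\sum_{\substack{\rho\cap Q^\circ\neq\emptyset\\ R_\rho\text{ bounded}}}(-1)^{\dim\rho}\,\theta_{M_\rho}.
\end{equation}

Let $x\in R_\rho$, with $\sigma$ and $\tau$ as above. The tangent cone of $R_\rho$ at $x$ is
$$Z=(\bar\rho+V_\sigma)\cap(C_B+V_\tau),$$
and its lineality space is $V_\sigma\cap V_\tau$. So the vertices of $R_\rho$ are corners. Likewise, each edge of $R_\rho$ is parallel to a one-dimensional partition subspace, that is, to some $e_X$ with $\emptyset\neq X\neq E$. Hence $\ell$ is not constant on any edge.

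It follows that $\ell$ has a unique maximum on each bounded $R_\rho$, attained at a corner. Conversely, if $\ell$ has a maximum on $R_\rho$, then $R_\rho$ is bounded. This is because its recession cone lies in $C_B$, and $\ell>0$ on $C_B\setminus\{0\}$. We may therefore group the terms of (\ref{cells}) by the corner at which the maximum occurs.

Fix a corner $x$. The braid cones $\rho$ with $x\in\bar\rho$ are obtained by replacing each block $E_a$ of $\sigma$ by an ordered partition $\rho_a$ of $E_a$. For these,
$$\dim\rho=k-1+\sum_a\dim\rho_a\qquad\text{and}\qquad M_\rho=\bigoplus_a(M_a)_{\rho_a}.$$

Since $V=V_\sigma\oplus V_\tau$, the tangent cone splits as $Z=Z'\oplus Z''$. Here $Z'$ is the projection of $\bar\rho$ to $V_\tau$ along $V_\sigma$, and $Z''$ is the projection of $C_B$ to $V_\sigma$ along $V_\tau$. The same splitting shows that $(\rho+V_\sigma)\cap(C_B^\circ+V_\tau)$ is nonempty. Near $x$, the set $\rho\cap Q^\circ$ agrees with the translate of this cone by $x$. So every such $\rho$ meets $Q^\circ$.

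Now $x$ is the unique maximum of $\ell$ on $R_\rho$ if and only if $\ell$ is strictly negative on both $Z'\setminus\{0\}$ and $Z''\setminus\{0\}$.

The condition on $Z''$ does not involve $\rho$. It says that $\ell''<0$ on $C_B\setminus\tau$, that is, that $x$ is a peak.

The cone $Z'$ is generated by the projections of the vectors $e_Y$, where $Y$ runs over the nonempty proper initial unions of blocks of the various $\rho_a$. These projections are nonzero, and $\ell$ takes the value $\ell'(e_Y)=\ell_a(Y)$ on them. So the condition on $Z'$ says that each $\rho_a$ is $\ell_a$-negative.

Thus a corner that is not a peak contributes nothing to (\ref{cells}). By lemma \ref{inherit} and proposition \ref{halfspace}, a peak contributes
\begin{align*}
(-1)^{k-1}\prod_{a=1}^k\ \sum_{\rho_a\ \ell_a\text{-negative}}(-1)^{\dim\rho_a}\,\theta_{(M_a)_{\rho_a}}
&=(-1)^{k-1}\prod_{a=1}^k\big(-t\,\beta_{\ell_a}(M_a;1+t)\big)\\
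&=-W(B,x).\qedhere
\end{align*}
\end{proof}

This already proves the $g$-positivity conjecture. It remains to extract the factor $1+t$.

\begin{lemma}\label{origin}
Let $x$ be a peak of $B$. Then every block $E_a$ has at least two elements. If $W(B,x)$ does not vanish at $t=-1$, then $x=0$.
\end{lemma}

\begin{proof}
On $C_B\setminus\{0\}$ we have $\ell>0$ and $\ell''\leq0$, so $\ell'>0$ there. The cone $C_B$ contains $e_i$ for $i\in B$ and $-e_i$ for $i\notin B$. Hence $\ell_a$ is positive on $B\cap E_a$ and negative on $E_a\setminus B$. Since $\ell_a(E_a)=0$, it follows that $|E_a|\geq2$.

Suppose that $\beta_{\ell_a}(M_a;0)\neq0$ for every $a$. By lemma \ref{spans}, $B\cap E_a$ spans $M_a$ for every $a$. So $B$ spans $M_x$, and is therefore a basis of $M_x$. This means that $x\in C_B$. But $x\in V_\sigma$, so $\ell'(x)=0$. As $\ell'>0$ on $C_B\setminus\{0\}$, we conclude that $x=0$.
\end{proof}

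\begin{proof}[Proof of theorem \ref{gpos}]
Expand the product in each $W(B,x)$ in powers of $q=1+t$. Theorem \ref{peaks} then writes $g_M$ as a sum of terms $t^k(1+t)^p$ with $k\geq1$ and $p\geq0$. By lemma \ref{origin}, the terms with $p=0$ occur only at $x=0$, where $k=1$. So
$$g_M(t)=bt+t(1+t)\,r_M(t)$$
for some integer $b$ and some $r_M$ with nonnegative integer coefficients. Setting $t=-1$ and using (\ref{minusone}) gives $b=1$.

A matroid with a loop or co-loop has $g_M=0$. Any other matroid is a direct sum of connected matroids on at least two elements, and $g$ is multiplicative.
\end{proof}

\begin{remark}
If $W(B,x)\neq0$, then each $M_a$ has nonzero beta invariant and at least two elements, so it is connected and has no loops or co-loops. The sets $F_a$ are then cyclic flats of $M$. For a uniform matroid, therefore, only the origin contributes.
\end{remark}

\begin{example}
Let $M$ be the Fano matroid, with its points named and ordered as $a$, $ab$, $b$, $ac$, $c$, $bc$, $abc$. Choose $w$ so that the heaviest basis is $B=\{a,b,c\}$, and use this order to build $\ell_B$.

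The origin is a peak of $B$, and the recursion gives $\beta_{\ell_B}(M;q)=1+2q$. Three other peaks contribute, each with $W=t^2(1+t)$. Two are peaks of $B$, on the rays of the lines $\{a,bc,abc\}$ and $\{b,ac,abc\}$. The third lies on the ray of the line $\{ab,ac,bc\}$, and belongs to a basis meeting that line once. Hence
$$g_M(t)=t\big(1+2(1+t)\big)+3t^2(1+t)=3t+5t^2+3t^3.$$
This agrees with the formula for sparse paving matroids in \cite{FerSch}.
\end{example}

Theorem \ref{faces} gives necessary conditions on the $f$-vectors of tropical linear spaces, and we do not claim that they are sufficient.

\begin{problem}
Which sequences $(b_i)$ arise in theorem \ref{faces} from matroidal subdivisions of $\Delta(d,n)$?
\end{problem}

\end{document}
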